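\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rmk}[lem]{Remark}
\newtheorem{exam}[lem]{Example}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Cc}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\operatorname{Id}}

\title[The standard map with quasi-periodic forcing]{Statistical properties and momentum diffusion for the standard map with quasi-periodic forcing}
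\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Chirikov standard map with a fixed coefficient $L$, driven by a small torque that is quasi-periodic in time. With $d\ge2$ frequencies the torque can be real-analytic. The system is then a single real-analytic volume-preserving diffeomorphism, whose driving has zero entropy. For every large $L$ and most torques of size $L^{-1/20}$, we prove ergodicity, positivity of the Lyapunov exponent almost everywhere, exponential decay of correlations and the invariance principle. The rescaled momentum converges to Brownian motion, with diffusion constant asymptotic to Chirikov's value $L^2/2$. For every $L>0$, including the nearly integrable range, the same qualitative conclusions hold for almost every frequency vector and suitable torques that are arbitrarily small in $C^s$, $s<d/6$.
\end{abstract}

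\maketitle

\section{Introduction and statement of results}

A deterministic system is chaotic in the statistical sense when observations along a randomly chosen orbit obey the limit laws of probability theory. The basic instances are the Strong Law, the Central Limit Theorem and decay of correlations. In Hamiltonian dynamics the usual testing ground is the standard map
\[
p_{n+1}=p_n+L\sin 2\pi x_n,\qquad x_{n+1}=x_n+p_{n+1}.
\]
In Chirikov's picture \cite{Chi}, the angles $x_n$ are nearly independent modulo $1$ when $L$ is large. The momentum should then perform a Brownian motion with diffusion constant close to $L^2/2$.

\medskip
\noindent{\it Difficulties and challenges.}

Near the circles $\cos2\pi x=0$ the map can exchange expanding and contracting directions, and so undo the effect of any number of earlier iterates. For a residual set of large $L$ this produces elliptic islands \cite{Du}, and the map is not ergodic. Positivity of the metric entropy for all large $L$ was proved only recently \cite{OAI,Sl}. Those proofs allow an exceptional set of positive area, and they do not give ergodicity or limit laws.

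Blumenthal \cite{Bl} obtained all three limit laws for compositions of standard maps whose coefficients grow like a large power of the time. In that setting almost every orbit visits the critical region finitely often. The diffusion limit of \cite{BDZ} concerns times $o(L^{1/4})$ as $L\to\infty$. Our aim is to keep $L$ fixed and let time go to infinity.

\medskip
\noindent{\it Results in this paper.}

We add to the $n$-th kick a torque $g(\theta+n\omega)$, where $g$ is a small function on a torus. For most real-analytic $g$ we establish ergodicity, exponential mixing and Chirikov's diffusion law (Theorems \ref{A}--\ref{C}). Probability serves only to select $g$. After that the dynamics is deterministic, the driving is a rotation, and typical orbits visit the critical region with positive frequency. To our knowledge, these are the first such results for the standard map with bounded coefficient and driving of zero entropy. Theorem \ref{D} treats every $L>0$.

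The proof combines two facts. First, among $N$ consecutive torques, any bounded number have conditional density at most $\exp(CN^\alpha)$ given the others, where $\alpha<1$. Second, eighteen steps with random torques, placed between two \emph{arbitrary} compositions, make their mixing bounds multiply. The time scale can therefore be doubled at a subexponential cost, and the resulting losses in the mixing rate are summable.

\medskip
\noindent{\it Related prior work.}

Much more is known when the driving has positive entropy. For independent noise, see \cite{BXY1,BXY2} on exponents and annealed correlations. Almost sure exponential mixing for independent random maps is proved in \cite{BCG,DD}, and for the standard map with independent uniform phases in \cite{LS}. For driving by an Anosov map, see \cite{BC}. Closest in spirit to our work is \cite{DFO}, where a random word of length $n$ is repeated periodically and limit laws are obtained up to times exponential in $n$. Quasi-periodically driven rotors are familiar in physics; see for instance \cite{CGS}.

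Several ideas below come from elsewhere. The expansion over paths in Fourier space is that of Rechester, Rosenbluth and White \cite{RRW}. Passing from second moments to almost sure mixing follows \cite{DKK}. Using the sampling function as the parameter in a multiscale induction comes from the theory of quasi-periodic Schr\"odinger operators \cite{Cha,Chu}. Lemma \ref{gap} is modeled on Margulis-type expanders \cite{GG}, and our use of cumulants follows \cite{BG}.

\subsection{Statement of results}

\subsubsection*{Definition of model}
Let $\T=\R/\Z$, $L>0$ and $f(x)=2x+L\sin2\pi x$. For a \emph{torque} $a\in\R$ define $F_a:\T^2\to\T^2$ by
\[
F_a(x,y)=(f(x)+a-y,\ x).
\]
Given $\omega\in\R^d$ and $g:\T^d\to\R$, put $a_n=g(\theta+n\omega)$ and
\[
F^n_\theta=F_{a_{n-1}}\circ\cdots\circ F_{a_0},\qquad \mathcal F(\theta,z)=(\theta+\omega,F_{g(\theta)}z).
\]
Along an orbit $(x_n,y_n)$ lifted to $\R^2$, the momentum $p_n=x_n-y_n$ satisfies
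\begin{equation}\label{mom}
p_{n+1}=p_n+L\sin2\pi x_n+g(\theta+n\omega),\qquad x_{n+1}=x_n+p_{n+1}.
\end{equation}

Fix $\omega$ and positive constants $\gamma,\tau,\tau',\beta,\rho$ such that
\begin{itemize}
\item[(H1)] $\dist(n\omega,\Z^d)\ge\gamma n^{-\tau}$ for all $n\ge1$;
\item[(H2)] $\dist(\nu\cdot\omega,\Z)\ge\gamma|\nu|^{-\tau'}$ for all $\nu\in\Z^d\setminus\{0\}$;
\item[(H3)] $\beta\tau<1$.
\end{itemize}
The word `most' refers to the law of
\begin{equation}\label{field}
g(\theta)=\epsilon\sum_{\nu\in\Z^d\setminus\{0\}}e^{-\rho|\nu|^\beta}\big(X_\nu\cos2\pi\nu\cdot\theta+Y_\nu\sin2\pi\nu\cdot\theta\big),
\end{equation}
where the $X_\nu,Y_\nu$ are independent standard Gaussians.

\subsubsection*{Results}
{\it There is $L_0=L_0(d,\gamma,\tau,\beta,\rho)$ such that, whenever $L\ge L_0$ and $L^{-1/20}\le\epsilon\le1$, Theorems \ref{A}--\ref{C} hold for all $g$ in a set of probability at least $1-L^{-1/100}$, with $\lambda=10^{-5}\log L$.}

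\begin{thmA}\label{A}
Lebesgue measure on $\T^{d+2}$ is ergodic for $\mathcal F$. In particular, for $\phi\in L^1(\T^2)$ we have $\frac1N\sum_{n<N}\phi(F^n_\theta z)\to\int\phi$ for almost every $(\theta,z)$. Moreover, $\lim\frac1n\log\|(dF^n_\theta)_z\|\ge\lambda$ almost everywhere.
\end{thmA}

\begin{thmA}\label{B}
The following hold for almost every $\theta$, with $z$ uniformly distributed on $\T^2$.
\begin{itemize}
\item[(a)] For every H\"older $\phi:\T^2\to\R$ with $\int\phi=0$, the process $N^{-1/2}\sum_{n<\lfloor Nt\rfloor}\phi(F^n_\theta z)$, $0\le t\le1$, converges in law to a Brownian motion of variance
\[
v(\phi)=\int\phi^2+2\sum_{n\ge1}\iint\phi\cdot\phi\circ F^n_\theta\,dz\,d\theta\ \ge0.
\]
\item[(b)] The process $N^{-1/2}(p_{\lfloor Nt\rfloor}-p_0)$ converges in law to a Brownian motion of variance $D>0$, and $\frac1N\int(p_N-p_0)^2dz\to D$. The constant $D$ does not depend on $\theta$.
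\item[(c)] We have $|D/L^2-\frac12|\le L^{-1/100}$.
\end{itemize}
\end{thmA}

\begin{thmA}\label{C}
There is $K\in L^2(\T^d)$ such that for almost every $\theta$, all $s\in(0,2]$, all $\phi,\psi\in H^s(\T^2)$ and all $n\ge0$,
\[
\Big|\int\phi\circ F^n_\theta\cdot\psi-\int\phi\int\psi\Big|\le K(\theta)\,e^{-\lambda sn}\,\|\phi\|_{H^s}\|\psi\|_{H^s}.
\]
\end{thmA}

The last theorem has no largeness assumption. It applies, for instance, when invariant circles confine the momentum of the unforced map.

\begin{thmA}\label{D}
Let $L>0$, $0<s<1/(6\tau)$ and $\delta>0$. Let $g_0$ be a real trigonometric polynomial of mean zero, for example $g_0=0$. There is a function $g$ of mean zero with
\[
\|g-g_0\|_{C^s}<\delta,\qquad \hat g(\nu)=O(e^{-c|\nu|^\beta})\ \text{ for some }c>0,
\]
for which the conclusions of Theorems \ref{A}, \ref{B}(a),(b) and \ref{C} hold with some $\lambda>0$.
\end{thmA}

\begin{exam}
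By the Borel--Cantelli lemma, almost every $\omega$ satisfies (H1) and (H2) for any $\tau>1/d$ and $\tau'>d$. For $d\ge2$ we may thus take $\beta=1$, so that $g$ is analytic in a strip of any prescribed width, or $1<\beta<d$, so that $g$ is entire. For $d=1$ we obtain Gevrey torques. Theorem \ref{D} applies to every $s<d/6$.
\end{exam}

\begin{rmk}
By (H2) we can solve $u(\theta+\omega)-2u(\theta)+u(\theta-\omega)=g(\theta)$. In the variable $\tilde x_n=x_n-u(\theta+n\omega)$ the model reads $\tilde x_{n+1}-2\tilde x_n+\tilde x_{n-1}=L\sin2\pi(\tilde x_n+u(\theta+n\omega))$. This is the kicked rotor with a modulated phase.

We prove nothing about the unforced map, whose ergodicity for typical $L$ remains open. The proof also uses infinitely many Fourier coefficients of $g$, so it does not cover trigonometric polynomials. The numerical constants have not been optimized.
\end{rmk}

\subsubsection*{Plan for the paper}
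In \S\ref{s2} we study independent torques. In \S\ref{s3} we introduce a measure of mixing that is nearly submultiplicative on average. The induction on scales is carried out in \S\ref{s4}. Decay of correlations and the Strong Law are deduced in \S\ref{s5}, and the Central Limit Theorem in \S\ref{s6}. In \S\ref{s7} we verify the hypotheses of the induction, estimate $D$, and complete the proofs. Two classical estimates are proved in the Appendix.

\subsubsection*{Notation and conventions}
We write $|\cdot|$ for the maximum norm, $e(t)=e^{2\pi it}$, $e_\xi(z)=e(\xi\cdot z)$ and $\Z^2_*=\Z^2\setminus\{0\}$. The space of mean-zero functions in $L^2(\T^2)$ is $L^2_0$, and $\|\phi\|_{H^s}^2=\sum|\xi|^{2s}|\hat\phi(\xi)|^2$. Infinite matrices act on row vectors, and $\|\cdot\|$ is their norm on $\ell^2$. Let $\Lambda$ be the least power of $2$ with
\[
\Lambda\ge100\max\{L,L^{-1}\}.
\]
Unless stated otherwise, $C$ and $c$ are positive absolute constants.

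\section{The random phase model; finite-time mixing estimates}\label{s2}

When the torques are independent and uniform on $\T$, the squared Fourier coefficients of an observable evolve by a Markov chain. In \S\ref{s21} we show that this chain spreads out in a bounded number of steps and contracts $\ell^2$. In \S\ref{s22} we deduce mixing estimates for small independent torques.

\subsection{A Markov chain on Fourier modes}\label{s21}

For an area-preserving diffeomorphism $G$ of $\T^2$, the operator $U_G\phi=\phi\circ G$ is unitary on $L^2_0$. Hence
\[
P_G(\xi,\eta)=|\langle e_\xi\circ G,e_\eta\rangle|^2,\qquad\xi,\eta\in\Z^2_*,
\]
is doubly stochastic, and has norm at most $1$ on every $\ell^u$. In terms of Bessel functions,
\begin{equation}\label{JA}
e_{(k,l)}\circ F_a=e(ka)\sum_jJ_{j-2k}(2\pi kL)\,e_{(l+j,-k)}.
\end{equation}
Thus $P:=P_{F_a}$ does not depend on $a$. It describes the chain that jumps from $(k,l)$ to $(l+j,-k)$ with probability $\mu_k(j)=J_{j-2k}(2\pi kL)^2$.

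In two steps, the intermediate state is determined by the initial and final states. Also $\mu_{-k}(-j)=\mu_k(j)$. Writing $(k,l)^*=(l,k)$, we get
\begin{equation}\label{sym}
P_{F_0\circ F_0}=P^2,\qquad P(\xi,\eta)=P(\eta^*,\xi^*).
\end{equation}
Lemma \ref{bessel} gives
\begin{equation}\label{lu}
\sum_j\mu_k(j)^u\le C_u\Lambda(1+|k|)^{1-u},\qquad1<u<2.
\end{equation}

\begin{lem}\label{spread}
For all $\xi,\eta\in\Z^2_*$ we have $P^{16}(\xi,\eta)\le\Lambda^C\max\{|\xi|,|\eta|\}^{-2}$.
\end{lem}

\begin{proof}
Call a jump from $\xi=(k,l)$ \emph{regular} if $|j|\le(\Lambda|k|+|\xi|)/4$. An irregular jump has $|j-2k|\ge4\pi L|k|+|\xi|/4$. By Lemma \ref{bessel}, irregular jumps have total probability at most $C|\xi|^{-2}$. If $|k|<|\xi|/\Lambda$, a regular jump has $|l+j|\ge|\xi|/2$. In all cases a regular jump leads to a state of norm at least $|\xi|/\Lambda$.

For $k\ne0$, \eqref{lu} gives
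\[
\sum_\eta P^2(\xi,\eta)^{5/4}\le\Lambda^C\sum_{k'}\mu_k(k'-l)^{5/4}(1+|k'|)^{-1/4}.
\]
By \eqref{lu} again, the terms with $|k'|\ge|k|$ contribute at most $\Lambda^C|k|^{-1/2}$. By H\"older's inequality the others contribute at most
\[
\Lambda^C\Big(\sum_j\mu_k(j)^{15/8}\Big)^{2/3}\Big(\sum_{|k'|<|k|}(1+|k'|)^{-3/4}\Big)^{1/3}\le\Lambda^C|k|^{-7/12}|k|^{1/12}.
\]
Hence $\|P^2(\xi,\cdot)\|_{5/4}\le\Lambda^C|k|^{-2/5}$. If $|k|<|\xi|/\Lambda$, we apply this bound after one regular jump and estimate the irregular jumps by their total mass. Otherwise we apply it at once, and the third step does not increase the norm. With \eqref{sym} we obtain
\[
\|P^3(\xi,\cdot)\|_{5/4}+\|P^3(\cdot,\xi)\|_{5/4}\le\Lambda^C|\xi|^{-2/5}\qquad\text{for all }\xi\in\Z^2_*.
\]

Now fix $\xi$, put $R=\Lambda^{-15}|\xi|$, and let $\tilde P$ be the restriction of $P^3$ to states of norm at least $R$. It maps $\ell^1\to\ell^{5/4}$ and $\ell^5\to\ell^\infty$ with norm at most $\Lambda^CR^{-2/5}$. By Riesz--Thorin, the same bound holds from $\ell^u$ to $\ell^{u'}$ whenever $1/u-1/u'=1/5$. So $\tilde P^5$ maps $\ell^1\to\ell^\infty$ with norm at most $\Lambda^CR^{-2}$.

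During its first $15$ steps, the chain started at $\xi$ has norm at least $R$ until it makes an irregular jump. Therefore
\[
P^{15}(\xi,\eta)\le\tilde P^5(\xi,\eta)+CR^{-2}\le\Lambda^C|\xi|^{-2}.
\]
The columns of $P$ sum to $1$, so $P^{16}$ obeys the same bound. The bound in terms of $\eta$ follows from \eqref{sym}.
\end{proof}

\begin{lem}\label{gap}
For every $L>0$ we have $\|P^2\|<1$. For $L\ge1$ we have $\|P^2\|\le CL^{-1/4}$.
\end{lem}

\begin{proof}
We have $hP=S\Cc h$, where $\Cc$ convolves $h(k,\cdot)$ with $\mu_k$, and $S$ moves the value at $(k,l)$ to $(l,-k)$. So $\|P^2\|=\|\Cc S\Cc\|$. On the line $\{k\}\times\Z$, $k\ne0$, the operator $\Cc$ is the Fourier multiplier
\[
\sum_j\mu_k(j)e(jt)=\int_0^1e\big(kf(x+t)-kf(x)\big)dx=e(2kt)\,J_0(4\pi kL\sin\pi t).
\]
Let $0<\delta\le1$. On this line let $Z$ be the projection onto the frequencies with $\dist(t,\Z)\le\delta^2/(6|k|)$. On the line $k=0$ let $Z=\Id$. Then $Z$ commutes with $\Cc$, and
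\[
\|\Cc(\Id-Z)\|\le\vartheta:=\sup\{|J_0(t)|:t\ge4L\delta^2\}<1.
\]

Let $V=\{(k,l)\in\Z^2_*:|l|\le|k|\}$. It meets the $k$-th line in at most $3|k|$ points. On each line, then, $\one_VZ$ has Hilbert--Schmidt norm at most $\delta$, and so $\|\one_VZ\|\le\delta$. Since $S$ moves the complement of $V$ into $V$,
\[
\|ZSZ\|\le\|\one_VZ\|+\|Z\one_V\|\le2\delta.
\]
Thus $\|P^2\|\le2\delta+2\vartheta$. Taking $\delta=L^{-1/4}$ and using $|J_0(t)|\le Ct^{-1/2}$ gives the second claim.

For the first, take $\delta=1/4$ and suppose that $\|\Cc S\Cc h_n\|\to1$ for unit vectors $h_n$. Since $\vartheta<1$, both $(\Id-Z)\Cc h_n$ and $(\Id-Z)S\Cc h_n$ tend to $0$. Then $\|ZSZ\Cc h_n\|\to1$, which contradicts $\|ZSZ\|\le1/2$.
\end{proof}

\subsection{Finite-time mixing estimates}\label{s22}

We will use the following remark repeatedly.

\begin{rmk}\label{gauss}
Let $a$ be a Gaussian vector with covariance $\Sigma\ge\sigma^2\Id$, where $0<\sigma\le1$. Then $a$ has the law of $a^0+\sigma\zeta$, with $\zeta$ standard Gaussian and independent of $a^0$. The conditional covariance of any $j$ coordinates given the others is the inverse of a principal submatrix of $\Sigma^{-1}$, so it is again at least $\sigma^2\Id$. A normal variable of variance $\sigma^2$ has density at most $2/\sigma$ modulo $1$. Hence the conditional density of these $j$ coordinates on $\T^j$ is at most $(2/\sigma)^j$.
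\end{rmk}

For $a\in\R^n$ write $U_a\phi=\phi\circ F_{a_{n-1}}\circ\cdots\circ F_{a_0}$.

\begin{defn}
A pair $(\sigma,\kappa)$ with $0<\sigma\le1$ and $0<\kappa\le\log\Lambda$ is \emph{admissible} if
\[
\E\tr(U_aAU_a^*B)\le e^{-\kappa n}\|A\|_{HS}\|B\|_{HS},\qquad a=a^0+\sigma\zeta,
\]
for all $n\ge8$, all $a^0\in\R^n$ and all nonnegative Hilbert--Schmidt operators $A,B$ on $L^2_0$. Here $\zeta$ is a standard Gaussian vector.
\end{defn}

For operators of rank one, this says that $\E|\langle U_a\phi,\psi\rangle|^2\le e^{-\kappa n}\|\phi\|_2^2\|\psi\|_2^2$.

\begin{prop}\label{iid}
\begin{itemize}
\item[(a)] We have $\int_{\T^n}|\langle U_ae_\xi,e_\eta\rangle|^2da=P^n(\xi,\eta)$.
\item[(b)] A pair $(\sigma,\kappa)$ in the above range is admissible if $2\sigma^{-1}\|P^2\|^{1/3}\le e^{-\kappa}$.
\item[(c)] For each $L>0$ there is $c_L\in(0,1)$ such that $(\sigma,c_L\sigma^2)$ is admissible for all $\sigma\in(0,1]$.
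\end{itemize}
\end{prop}

\begin{proof}
We work in the Hilbert space of Hilbert--Schmidt operators, written as matrices in the basis $e_\xi$. Let $\Uc A=U_{F_0}AU_{F_0}^*$. Let $\Mc$ be the orthogonal projection that deletes the entries indexed by $(k,l),(k',l')$ with $k\ne k'$. By \eqref{JA}, one step with a uniform torque acts on average as $\Uc\Mc$.

Formula \eqref{JA} also shows that $\Mc\Uc\Mc A$ is always diagonal, and that $\Mc\Uc$ acts on diagonal matrices as $P$. This gives (a). Since $(\Uc\Mc)^n=\Uc(\Mc\Uc)^{n-2}\Mc\Uc\Mc$, it also gives
\[
\|(\Uc\Mc)^n\|\le\|P^{n-2}\|.
\]
For $n\ge8$ the right side is at most $\|P^2\|^{n/3}$. The trace in the definition is nonnegative, so (b) follows from Remark \ref{gauss}.

For (c), one step with a Gaussian torque acts on average as $\Uc\Mc'$. Here $\Mc'$ multiplies each entry by a number of modulus $e^{-2\pi^2\sigma^2(k-k')^2}$, which equals $1$ when $k=k'$. Let $A_0,\dots,A_4$ be successive images of a unit vector $A_0$ under such steps, and put $\delta_j=\|(\Id-\Mc)A_j\|_{HS}$. Then
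\[
\|A_4\|_{HS}^2\le1-\frac{\sigma^2}2\sum_{j<4}\delta_j^2,\qquad\|A_4\|_{HS}\le\|P^2\|+\sum_{j<4}\delta_j.
\]
Use the first bound if $\sum\delta_j\ge(1-\|P^2\|)/2$, and the second otherwise. By Lemma \ref{gap}, any four consecutive steps contract by a factor $1-c(L)\sigma^2$ with $c(L)>0$.
\end{proof}

\section{Joining two compositions}\label{s3}

The composition of two maps that mix well need not mix, since the second may undo the first. In \S\ref{s31} we show that a few random steps between them prevent this on average. In \S\ref{s32} we express the result through a single number $q_m(G)$, to which Markov's inequality can be applied.

\subsection{Transfer of energy between scales}\label{s31}

Let $\chi(v)=(1-|v_1|)_+(1-|v_2|)_+$ on $\R^2$. For $i\ge1$ let $H_i$ be the periodization of $4^i\chi(2^iv)$. Its Fourier coefficients $\hat\chi(2^{-i}\xi)$ lie in $[0,1]$, sum to $H_i(0)=4^i$, and are at least $(2/\pi)^4$ for $|\xi|\le2^{i-1}$. Put $w_i(\xi)=2^{-i}\hat\chi(2^{-i}\xi)$ for $\xi\in\Z^2_*$. Then
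\begin{equation}\label{w}
\|w_i\|_\infty\le2^{-i},\qquad\|w_i\|_1\le2^i,\qquad\|w_i\|_2\le1.
\end{equation}
Lemma \ref{spread} gives a constant $\Xi=\Lambda^C$ with
\begin{equation}\label{dom}
P^{16}(\xi,\eta)\le\Xi\sum_{i\ge1}w_i(\xi)w_i(\eta).
\end{equation}

For $\Phi\in L^2_0$ and an area-preserving diffeomorphism $G$, define a row vector $E(\Phi)$ and a matrix $Q_G$ by
\[
E_i(\Phi)=\sum_\xi w_i(\xi)|\hat\Phi(\xi)|^2,\qquad Q_G(i,j)=\sum_{\xi,\eta}w_i(\xi)P_G(\xi,\eta)w_j(\eta).
\]
All entries are nonnegative. By \eqref{w},
\begin{equation}\label{triv}
\|E(\Phi)\|_{\ell^2}\le\|\Phi\|_2^2,\qquad Q_G(i,j)\le2^{-|i-j|},\qquad\|Q_G\|\le3.
\end{equation}

Let $T_v$ denote translation by $v$. Since $F_b\circ F_a=F_0\circ T_{(a,-b)}\circ F_0$, a composition of $18$ maps $F_a$ has the form $F_0\circ W\circ F_0$, where
\[
W=T_{v_9}\circ F_0^2\circ T_{v_8}\circ\cdots\circ F_0^2\circ T_{v_1},\qquad F_0^2=F_0\circ F_0.
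\]
We call $W$ a \emph{junction}, and write $\int\cdot\,dW$ for the average over its $18$ torques in $\T^{18}$.

\begin{lem}\label{join}
Let $\Phi,\Psi\in L^2_0$ and let $G,G'$ be area-preserving diffeomorphisms. Then, entry by entry,
\begin{gather*}
\int|\langle\Phi\circ W,\Psi\rangle|^2dW\le\Xi\,\langle E(\Phi),E(\Psi)\rangle,\\
\int E(\Phi\circ W\circ G)\,dW\le\Xi\,E(\Phi)Q_G,\qquad\int Q_{G'\circ W\circ G}\,dW\le\Xi\,Q_{G'}Q_G.
\end{gather*}
\end{lem}

\begin{proof}
Parseval's identity gives $\int|\langle\Phi\circ T_v,\Psi\rangle|^2dv=\sum|\hat\Phi(\xi)|^2|\hat\Psi(\xi)|^2$. Applying it nine times and using \eqref{sym}, we find
\[
\int|\langle\Phi\circ W,\Psi\rangle|^2dW=\sum_{\xi,\eta}|\hat\Phi(\xi)|^2P^{16}(\xi,\eta)|\hat\Psi(\eta)|^2.
\]
The first inequality now follows from \eqref{dom}. For the second, take $\Psi=e_\eta\circ G^{-1}$ and sum against $w_j(\eta)$. For the third, take $\Phi=e_\xi\circ G'$ in the second and sum against $w_i(\xi)$.
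\end{proof}

\subsection{Reduction to finitely many scales}\label{s32}

Let $G$ be a composition of at most $m$ maps $F_a$, and define the integer $r$ by $2^r=\Lambda^m$. Set
\[
q_m(G)=2^{-r}+\sum_{1\le i,j\le6r}Q_G(i,j).
\]
On scales finer than those in this sum, $G$ is indistinguishable from its derivative. For this reason $q_m(G)$ controls the whole matrix $Q_G$.

\begin{lem}\label{q}
\begin{itemize}
\item[(a)] We have $\|Q_G\|\le14r\,q_m(G)$.
\item[(b)] We have $\lim_{j\to\infty}Q_G(j,j)\ge c\int\|dG_z\|^{-1}dz$.
\item[(c)] If $G'$ is obtained from $G$ by changing each torque by at most $\Lambda^{-15m}$, then $q_m(G')\le2q_m(G)$.
\end{itemize}
\end{lem}

\begin{proof}
Expanding $H_i$ and $H_j$ in Fourier series gives
\begin{equation}\label{phys}
2^{i+j}Q_G(i,j)+1=\iint H_i(Gz'-Gz)H_j(z'-z)\,dz\,dz'.
\end{equation}
In the maximum norm, $\|dF_a\|\le\Lambda/10$ and $\|d^2F_a\|\le\Lambda/2$. By induction, $\|dG\|\le2^r$ and $\|d^2G\|\le2^{2r}$.

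Let $|h|\le r$, $j\ge5r$ and $i=j+h$. Substitute $z'=z+2^{-j}u$, $|u|\le1$, in \eqref{phys}. For a lift of $G$ we have $|Gz'-Gz|\le1/2$, so the periodization plays no role. The function $\chi$ is $2$-Lipschitz and has integral $1$, so Taylor's formula gives
\begin{equation}\label{lin}
|Q_G(j+h,j)-Q^\infty(h)|\le2^{4r+1-j},\qquad Q^\infty(h):=2^h\iint\chi(2^h\,dG_zu)\,\chi(u)\,du\,dz.
\end{equation}

In particular $Q_G(j+h,j)\le Q_G(5r+h,5r)+4\cdot2^{-r}$. It follows that every entry with $|i-j|\le r$ is at most $4q_m(G)$. By \eqref{triv}, the remaining entries of any row or column sum to at most $2^{1-r}$. All row and column sums are therefore at most $14r\,q_m(G)$, and (a) follows from Schur's test.

Since $\det dG_z=1$, the set $\{u:|u|\le\frac12,\ |dG_zu|\le\frac12\}$ has area at least $c\|dG_z\|^{-1}$. So (b) follows from \eqref{lin} with $h=0$.

In (c), the maps $G$ and $G'$ differ by at most $2^{-14r}$ uniformly, and $\Lip H_i\le2\cdot8^i$. By \eqref{phys}, $|Q_G(i,j)-Q_{G'}(i,j)|\le4^{i+1}2^{-j}2^{-14r}$. The sum of these bounds over $i,j\le6r$ is at most $6\cdot2^{-2r}\le q_m(G)$.
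\end{proof}

\begin{prop}\label{submult}
If $G,G'$ are compositions of at most $m-16$ maps $F_a$, then
\[
\int q_{2m}(G'\circ W\circ G)\,dW\le(\Lambda m)^C\,q_m(G')\,q_m(G),
\]
where $q_{2m}$ is defined by the same formula with $2r$ in place of $r$.
\end{prop}

\begin{proof}
By Lemma \ref{join}, the left side is at most $2^{-2r}+(12r)^2\,\Xi\,\|Q_{G'}\|\|Q_G\|$. Now use Lemma \ref{q}(a), together with $q_m\ge2^{-r}$ and $r\le\Lambda m$.
\end{proof}

\section{Mixing on all time scales}\label{s4}

We now turn to quasi-periodic torques. After stating the main estimate, we select the function $g$ in \S\ref{s41} by induction on scales. The estimate is then proved in \S\ref{s42}.

\medskip
{\it In \S\ref{s4}--\S\ref{s6} we assume that
\begin{equation}\label{gen}
g(\theta)=g_0(\theta)+\sum_{\nu\ne0}c_\nu\big(X_\nu\cos2\pi\nu\cdot\theta+Y_\nu\sin2\pi\nu\cdot\theta\big),
\end{equation}
where $g_0$ is a trigonometric polynomial of mean zero and the $c_\nu\ge0$ decay faster than any power of $|\nu|$. The covariance matrix $\Sigma_n$ of $n$ consecutive torques does not depend on $\theta$. We assume that for some $\alpha\in(0,1)$, $b\ge1$, integer $m\ge26$ and admissible pair $(\sigma,\kappa)$:
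\begin{itemize}
\item[(A1)] $\Sigma_{2m^2}\ge\sigma^2\Id$;
\item[(A2)] $\Sigma_n\ge\sigma_n^2\Id$ for all $n\ge m^2$, where $\sigma_n=(\Lambda m)^{-b(n/m^2)^\alpha}$;
\item[(A3)] $\kappa m\ge C_0\log(\Lambda m)$, where $C_0=C_0(d,\alpha,b)$ is sufficiently large.
\end{itemize}}

\begin{prop}\label{main}
There are an event $\Gc$ with
\[
\P(\Gc^c)\le\P(\Lip g>\Lambda^m)+2e^{-\kappa m^2/16},
\]
and integers $n_1=2m^2,n_2,n_3,\dots$, such that the following hold for every $\theta$.
\begin{itemize}
\item[(a)] Let $n\ge n_\ell$, and let $I\supset[0,n)$ be an interval of at most $\ell n$ integers. Let $\Phi,\Psi$ be measurable functions of $(a_j)_{j\in I\setminus[0,n)}$ with values in the unit ball of $L^2_0$. Then
\[
\E\big[\one_\Gc\,|\langle\Phi\circ F^n_\theta,\Psi\rangle|^2\big]\le e^{-\kappa n/256}.
\]
\item[(b)] For $n\ge n_1$ we have $\E\big[\one_\Gc\int\|(dF^n_\theta)_z\|^{-1}dz\big]\le Ce^{-\kappa n/256}$.
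\end{itemize}
\end{prop}

\subsection{Construction of the event $\Gc$}\label{s41}

Define junctions $W(\theta)$ and \emph{blocks} $G_n(\theta)$ by
\[
F^{18}_\theta=F_0\circ W(\theta)\circ F_0,\qquad G_n(\theta)=F_0\circ F^{n-18}_{\theta+18\omega}\circ F_0.
\]
Thus $W(\theta)$ depends on $a_0,\dots,a_{17}$, while $G_n(\theta)$ depends on $a_{18},\dots,a_{n-1}$. We have
\begin{equation}\label{double}
G_{2n}(\theta)=G_n(\theta+n\omega)\circ W(\theta+n\omega)\circ G_n(\theta).
\end{equation}

We will not control every block at a given scale. Instead we control a product over many consecutive blocks, uniformly in $\theta$. For $k\ge0$ let $m_k=2^km$, let $M_k/m$ be the least power of $2$ that is at least $(k+1)^2$, and put $N_k=M_km_k$. Then $N_0=m^2$, and $N_{k+1}/N_k$ is an integer not exceeding $16$. Set
\[
\Pi_k(\theta)=\prod_{0\le t<M_k}q_{m_k}\big(G_{m_k}(\theta+tm_k\omega)\big).
\]
Let $\kappa_{-1}=\kappa$ and $\kappa_k=\frac\kappa4(1+\frac1{k+1})$ for $k\ge0$, so that $\kappa_{k-1}-\kappa_k\ge\kappa/(4(k+1)^2)$. Define
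\[
\Gc_{-1}=\{\Lip g\le\Lambda^m\},\qquad\Gc_k=\Gc_{k-1}\cap\Big\{\sup_\theta\Pi_k(\theta)\le e^{-\kappa_kN_k}\Big\},\qquad\Gc=\bigcap_k\Gc_k.
\]

The logarithmic cost of one junction at scale $k$ will be
\[
\varrho_k(\ell)=C_1\log(\Lambda m_k)+18\log(2/\sigma_{32\ell N_k}),
\]
where $C_1$ is a large absolute constant. By the definition of $\sigma_n$, we have $\varrho_k(\ell)\le Cb\,\ell(k+1)^22^{\alpha k}\log(\Lambda m)$. Since $\alpha<1$, (A3) implies that
\begin{equation}\label{cost}
\varrho_k(\ell)+1\le\frac{\kappa m_k}{16(k+1)^2}
\end{equation}
holds for $\ell=1$ and all $k\ge0$. For any other $\ell$ it holds for all large $k$.

\begin{lem}\label{step}
For all $k\ge0$ and all $\theta$, we have $\E[\one_{\Gc_{k-1}}\Pi_k(\theta)]\le\exp\big(M_k\varrho_k(1)-\kappa_{k-1}N_k\big)$.
\end{lem}

\begin{proof}
Let $k=0$. By (A1) we may write the first $m^2$ torques as $a^0+\sigma\zeta$. Given $a^0$, the $m$ blocks are independent. Regard $w_i$ as a diagonal operator. Its Hilbert--Schmidt norm is at most $1$, and $Q_G(i,j)=\tr(U_Gw_iU_G^*w_j)$. The two outer factors $F_0$ of a block only conjugate $w_i$ and $w_j$ by unitaries. By admissibility, each factor of $\Pi_0$ has conditional mean at most
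\[
\Lambda^{-m}+36r^2e^{-\kappa(m-18)}\le(\Lambda m)^Ce^{-\kappa m},
\]
where we used $\kappa\le\log\Lambda$. This proves the case $k=0$.

Let $k\ge1$. Split each block by \eqref{double}, and let $\Pi'$ be the product of $q_{m_{k-1}}$ over the $2M_k$ halves. It is a product of $N_k/N_{k-1}$ translates of $\Pi_{k-1}$, so $\Pi'\le e^{-\kappa_{k-1}N_k}$ on $\Gc_{k-1}$.

Condition on all $a_j$, $0\le j<N_k$, except those in the $M_k$ middle junctions. This fixes the halves, and hence $\Pi'$. By (A2) and Remark \ref{gauss}, the remaining torques have density at most $(2/\sigma_{N_k})^{18M_k}$. Proposition \ref{submult}, applied to each block, gives $\E[\Pi_k/\Pi']\le e^{M_k\varrho_k(1)}$. Finally, $\one_{\Gc_{k-1}}\Pi_k\le e^{-\kappa_{k-1}N_k}\Pi_k/\Pi'$ pointwise.
\end{proof}

By Lemma \ref{step}, Markov's inequality and \eqref{cost}, for each $\theta$,
\[
\P\big(\Gc_{k-1}\cap\{\Pi_k(\theta)>2^{-M_k}e^{-\kappa_kN_k}\}\big)\le\exp\Big(-\frac{\kappa N_k}{8(k+1)^2}\Big)\le e^{-\kappa mm_k/8}.
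\]
On $\Gc_{-1}$, moving $\theta$ by at most $\Lambda^{-16m_k}$ increases $\Pi_k$ by a factor of at most $2^{M_k}$, by Lemma \ref{q}(c). A union bound over a grid of this mesh, together with (A3), gives
\[
\P(\Gc_{k-1}\setminus\Gc_k)\le\Lambda^{16dm_k}e^{-\kappa mm_k/8}\le e^{-2^k\kappa m^2/16}.
\]
Summing over $k$ gives the bound on $\P(\Gc^c)$ in Proposition \ref{main}.

\subsection{Proof of Proposition \ref{main}(a),(b)}\label{s42}

Let $k$ be the largest integer with $2N_k\le n$. Then $N_k+18\le n<32N_k$. Choose $n_\ell$ so that \eqref{cost} holds for this $k$ whenever $n\ge n_\ell$; the value $n_1=2m^2$ is allowed. With $M=M_k$, write
\[
F^n_\theta=G'\circ W^{(M)}\circ G^{(M-1)}\circ W^{(M-1)}\circ\cdots\circ G^{(0)}\circ W^{(0)}\circ F_0.
\]
Here $W^{(t)}=W(\theta+tm_k\omega)$, $G^{(t)}=G_{m_k}(\theta+tm_k\omega)$, and $G'$ depends only on the $a_j$ with $N_k+18\le j<n$.

Condition on all $a_j$, $j\in I$, except those in the $M+1$ junctions. This fixes $\Phi$, $\Psi$, $G'$ and the $G^{(t)}$. It also determines the event $\{\Pi_k(\theta)\le e^{-\kappa N_k/4}\}$. This event contains $\Gc$, so it suffices to estimate the conditional expectation on it.

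The torques in the junctions have conditional density at most $(2/\sigma_{32\ell N_k})^{18(M+1)}$. Integrate over $W^{(0)},\dots,W^{(M)}$ in this order, using Lemma \ref{join}. By \eqref{triv}, the uniform average of $|\langle\Phi\circ F^n_\theta,\Psi\rangle|^2$ is at most
\[
\Xi^{M+1}\big\langle E(\Phi\circ G')\,Q_{G^{(M-1)}}\cdots Q_{G^{(0)}},\ E(\Psi\circ F_0^{-1})\big\rangle\le\Xi^{M+1}\prod_{t<M}\|Q_{G^{(t)}}\|.
\]
By Lemma \ref{q}(a) and \eqref{cost}, the conditional expectation is at most
\[
e^{2M\varrho_k(\ell)}\,\Pi_k(\theta)\le e^{\kappa N_k/8}e^{-\kappa N_k/4}\le e^{-\kappa n/256}.
\]
This proves (a).

The third inequality of Lemma \ref{join} gives in the same way $\E[\one_\Gc Q_{F^n_\theta}(j,j)]\le9e^{-\kappa n/256}$ for every $j$. Now (b) follows from Lemma \ref{q}(b) and Fatou's lemma. \qed

\section{Decay of correlations and the Law of Large Numbers}\label{s5}

Proposition \ref{main} concerns averages over $g$. We now deduce statements about a single $g$.

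\begin{prop}\label{AC}
For almost every $g\in\Gc$, the conclusions of Theorems \ref{A} and \ref{C} hold with $\lambda=\kappa/1200$.
\end{prop}

\begin{proof}
Define
\[
K(\theta)^2=1+\sum_{n\ge0}e^{\kappa n/300}\sum_{\xi,\eta\in\Z^2_*}|\xi|^{-4}|\eta|^{-4}P_{F^n_\theta}(\xi,\eta).
\]
By Proposition \ref{main}(a) with $\ell=1$, we have $\E[\one_\Gc\int K^2d\theta]<\infty$. So $K\in L^2$ for almost every $g\in\Gc$. By Cauchy--Schwarz, for $\phi,\psi$ of mean zero,
\[
|\langle\phi\circ F^n_\theta,\psi\rangle|\le K(\theta)e^{-\kappa n/600}\|\phi\|_{H^2}\|\psi\|_{H^2}.
\]
Interpolating with the trivial $L^2$ bound gives the conclusion of Theorem \ref{C}.

Let $u\in L^2(\T^{d+2})$ be $\mathcal F$-invariant. Its average in $z$ is invariant under the rotation, hence constant by (H2), and we may assume that it is zero. Then $u$ lies in the closed span of the functions $e(\nu\cdot\theta)e_\xi(z)$ with $\xi\ne0$. We have just shown that correlations between such functions tend to $0$. Hence $\|u\|_2^2=\langle u\circ\mathcal F^n,u\rangle\to0$, and $\mathcal F$ is ergodic.

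By Proposition \ref{main}(b), the series $\sum_ne^{\kappa n/300}\|(dF^n_\theta)_z\|^{-1}$ converges for almost every $g\in\Gc$ and almost every $(\theta,z)$. The Lyapunov exponent exists almost everywhere by Kingman's theorem, and is therefore at least $\kappa/300$.
\end{proof}

\section{Central limit theorem}\label{s6}

In Proposition \ref{main}(a), the functions $\Phi$ and $\Psi$ need no regularity and may depend on the surrounding torques. This gives mixing of all orders (\S\ref{s61}), from which the invariance principle follows (\S\ref{s62}).

\medskip
{\it In this section, $C$ and $c$ may depend on the parameters of \S\ref{s4}, on the order $\ell$ and on the observable $\phi$. Cumulants are taken with respect to Lebesgue measure on $\T^2$.}

\subsection{Decay of cumulants}\label{s61}

\begin{lem}\label{cum}
For almost every $g\in\Gc$ there are integrable functions $\Gamma_\ell\ge1$ on $\T^d$, $\ell\ge2$, such that for every H\"older $\phi$ and all $0\le t_1\le\dots\le t_\ell$,
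\[
\big|\operatorname{cum}(\phi\circ F_\theta^{t_1},\dots,\phi\circ F_\theta^{t_\ell})\big|\le C\,\Gamma_\ell(\theta+t_1\omega)\,e^{-c(t_\ell-t_1)}.
\]
\end{lem}

\begin{proof}
By invariance of area we may take $t_1=0$. Put $t=t_\ell$, and first consider $Z_i=e_{\xi_i}\circ F_\theta^{t_i}$ with $\xi_i\in\Z^2$. Choose $h$ with $n:=t_{h+1}-t_h\ge t/\ell$.

The joint cumulant is a polynomial in the moments $\int\prod_{i\in S}Z_i$, $S\subset\{1,\dots,\ell\}$. It vanishes if each moment is replaced by the product of the moments over $S\cap[1,h]$ and $S\cap(h,\ell]$, since that is the case of two independent groups. So the cumulant is bounded by $C$ times the sum of the errors made in these replacements.

Each error has the form $\langle\Phi\circ F^n_{\theta+t_h\omega},\Psi\rangle$ with $\Phi,\Psi$ in the unit ball of $L^2_0$. Here $\Psi$ depends only on the $a_j$ with $0\le j<t_h$, and $\Phi$ only on those with $t_{h+1}\le j<t$. Since $t\le\ell n$, Proposition \ref{main}(a) gives
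\[
\E\big[\one_\Gc|\operatorname{cum}(Z_1,\dots,Z_\ell)|\big]\le Ce^{-\kappa t/(512\ell)},
\]
uniformly in $\theta$ and the $\xi_i$. (For $n<n_\ell$ this is trivial.) Hence, for almost every $g\in\Gc$, the function
\[
\Gamma_\ell(\theta)=1+\sum_{0\le t_2\le\dots\le t_\ell}e^{\kappa t_\ell/(600\ell)}\sum_{\xi_1,\dots,\xi_\ell}\frac{|\operatorname{cum}(Z_1,\dots,Z_\ell)|}{\prod_i(1+|\xi_i|)^3}
\]
is integrable.

A H\"older function $\phi$ differs uniformly from its Fej\'er mean of degree $R$ by at most $CR^{-c}$. By multilinearity, the cumulant in the lemma is at most $CR^{-c}+CR^{3\ell}e^{-\kappa t/(600\ell)}\Gamma_\ell(\theta)$. Take $R=\lceil e^{c't}\rceil$ with $c'>0$ small.
\end{proof}

\subsection{The invariance principle}\label{s62}

\begin{prop}\label{Bab}
For almost every $g\in\Gc$ the conclusion of Theorem \ref{B}(a) holds. So does that of Theorem \ref{B}(b), with $D=L^2v(\sin2\pi x)$, except possibly for the inequality $D>0$.
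\end{prop}

\begin{proof}
Fix $g$ as in Lemma \ref{cum}, and fix $\theta$ such that the Birkhoff averages of every $\Gamma_\ell$ along $\theta+n\omega$ converge to its integral. The series defining $v(\phi)$ converges absolutely, by Lemma \ref{cum} with $\ell=2$.

\smallskip
\noindent{\it Finite-dimensional distributions.} Let $h$ be a step function supported in $[0,1)$, and put $Z_N=N^{-1/2}\sum_nh(n/N)\,\phi\circ F^n_\theta$. Its mean is zero. Its $\ell$-th cumulant is bounded by $CN^{-\ell/2}\sum_{n<N}\Gamma_\ell(\theta+n\omega)$, which tends to $0$ for $\ell\ge3$.

In the variance, consider the terms with a fixed time lag. They converge by unique ergodicity of the rotation, since the correlation at that lag is a continuous function on $\T^d$. By Lemma \ref{cum}, the lags exceeding $n$ contribute $O(e^{-cn})$, uniformly in $N$. So the variance tends to $v(\phi)\int h^2$. By the method of moments and the Cram\'er--Wold device, the finite-dimensional distributions converge to those of Brownian motion.

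\smallskip
\noindent{\it Tightness.} Let $S_j=\sum_{n<j}\phi\circ F^n_\theta$. The fourth moment of a centered variable is its fourth cumulant plus three times its squared variance. Hence, with $u_n=C(\Gamma_2+\Gamma_4)(\theta+n\omega)$,
\[
\int(S_j-S_i)^4\le\Big(\sum_{i\le n<j}u_n\Big)^2\qquad\text{for all }i<j.
\]
By \cite[Theorem 10.2]{Bi}, such a family of bounds implies that $\max_{i\le n\le j}|S_n-S_i|\ge R$ has probability at most $CR^{-4}(\sum_{i\le n<j}u_n)^2$.

Divide $[0,N]$ into $M$ nearly equal intervals. By the choice of $\theta$, the probability that $S_n$ oscillates by more than $\delta\sqrt N$ on one of them has upper limit at most $C\delta^{-4}/M$ as $N\to\infty$. This gives tightness, and (a) follows.

\smallskip
\noindent{\it The momentum.} The function $g$ is smooth and has mean zero. By (H2) it is a smooth coboundary for the rotation, so its Birkhoff sums are bounded. By \eqref{mom}, $p_N-p_0=L\sum_{n<N}\sin2\pi x_n+O(1)$. Now apply the above to $\phi=\sin2\pi x$.
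\end{proof}

\section{The diffusion constant; completion of the proofs}\label{s7}

It remains to verify (A1)--(A3) and to estimate $D$. We do this for large $L$ in \S\ref{s71}, and for arbitrary $L$ in \S\ref{s72}.

\medskip
{\it Throughout this section, $\alpha\in(\beta\tau,1)$ is fixed, $\phi=\sin2\pi x$, and $R_n=\iint\phi\cdot\phi\circ F^n_\theta\,dz\,d\theta$. The integers $\Delta(n)$ and the weights $\varpi^{(n)}_\nu$ are those of Lemma \ref{ingham}.}

\subsection{Proof of Theorems \ref{A}--\ref{C}}\label{s71}

Here $C'$ denotes constants depending on $d,\gamma,\tau,\beta,\rho$. Take
\[
b=1,\qquad m=\max\{26,\lceil62C_0\rceil\},\qquad\kappa=\tfrac1{31}\log L.
\]
Note that $m$ does not depend on $L$. Condition (A3) holds once $\Lambda m\le L^2$.

For the function \eqref{field}, Lemma \ref{ingham} gives
\[
\Sigma_n\ge\tfrac12\epsilon^2e^{-2\rho\Delta(n)^\beta}\Id\ge\epsilon^2e^{-C'n^\alpha}\Id.
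\]
So for large $L$, (A2) holds, and (A1) holds with $\sigma=L^{-1/20}/C'$. By Lemma \ref{gap},
\begin{equation}\label{small}
2\sigma^{-1}\|P^2\|^{1/3}\le C'L^{-1/30}\le e^{-\kappa}.
\end{equation}
Hence $(\sigma,\kappa)$ is admissible, by Proposition \ref{iid}(b). Since $\E\Lip g\le C'$, we have $\P(\Gc^c)\le C'/L$. Propositions \ref{AC} and \ref{Bab} now apply, and $\kappa/1200\ge10^{-5}\log L$.

We turn to $D$. Clearly $R_0=1/2$, and integration in $y$ gives $R_1=0$. For $2\le n<2m^2$, Remark \ref{gauss}, Proposition \ref{iid}(a) and \eqref{small} give
\[
\E R_n^2\le(2/\sigma)^n\|P^n\|\le(2/\sigma)^n\|P^2\|^{n/3}\le(C'L^{-1/30})^n.
\]
For $n\ge2m^2$, Proposition \ref{main}(a) gives $\E[\one_\Gc|R_n|]\le e^{-\kappa n/512}$. Summing, and using $m\ge26$, we get
\[
\E\big[\one_\Gc\,|v(\phi)-\tfrac12|\big]\le C'L^{-1/30}.
\]
By Markov's inequality, $|v(\phi)-\frac12|\le L^{-1/60}$ on $\Gc$ outside a set of probability $C'L^{-1/60}$. For large $L$ this proves Theorem \ref{B}(c), and in particular $D>0$, with the stated probability. \qed

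\subsection{Proof of Theorem \ref{D}}\label{s72}

For small torques, $R_0$ need no longer dominate the series for $v(\phi)$. We use the following lower bound instead.

\begin{lem}\label{var}
Let $N\ge4$, $0<\sigma\le1$ and $a=a^0+\sigma\zeta$, where $a^0\in\R^N$ and $\zeta$ is standard Gaussian. Let $z_0$ be uniform and independent of $\zeta$, and put $z_{n+1}=F_{a_n}z_n$. Then $\E\big(\sum_{n<N}\phi(z_n)\big)^2\ge c\sigma^2N$.
\end{lem}

\begin{proof}
Each $z_n$ is uniform. Let $h_n(z)=\E[\sum_{n\le t<N}\phi(z_t)\mid z_n=z]$, so that $h_N=0$. These functions have mean zero and satisfy $h_n=\phi+(K_nh_{n+1})\circ F_0$, where $K_nh(x,y)=\E h(x+a_n,y)$. Write $h=h^\circ+h^\perp$ with $h^\circ(y)=\int h(x,y)\,dx$. The martingale increments $h_{n+1}(z_{n+1})-\E[h_{n+1}(z_{n+1})\mid z_n]$ of the sum are orthogonal, so
\[
\E\Big(\sum_{n<N}\phi(z_n)\Big)^2\ge\sum_{n=1}^N\big(\|h_n\|_2^2-\|K_{n-1}h_n\|_2^2\big)\ge\frac{\sigma^2}2\sum_{n=1}^N\|h_n^\perp\|_2^2.
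\]

The recursion reads $h_n=\phi(x)+h_{n+1}^\circ(x)+u_n$, with $\|u_n\|_2\le\|h_{n+1}^\perp\|_2$. The first two terms have zero average in $x$. Hence $\|h_n^\circ\|_2\le\|h_{n+1}^\perp\|_2$, and for $n\le N-2$,
\[
\|\phi\|_2\le\|h_n^\perp\|_2+\|u_n\|_2+\|h^\circ_{n+1}\|_2\le\|h_n^\perp\|_2+\|h_{n+1}^\perp\|_2+\|h_{n+2}^\perp\|_2.
\]
Square this and sum over $1\le n\le N-2$.
\end{proof}

Below, $C'$ and $c'$ may depend on all the data of Theorem \ref{D} but not on $m$, which will be taken large. Choose $s'>s$ and $t$ with $2\tau s'<t<1/3$. Put
\[
N=2m^2,\qquad\Delta=\Delta(N),\qquad\sigma=m^{-t},\qquad\kappa=c_L\sigma^2.
\]
The pair $(\sigma,\kappa)$ is admissible by Proposition \ref{iid}(c). Define $g$ by \eqref{gen}, with
\[
c_\nu^2=2\sigma^2\varpi^{(N)}_\nu+\sigma^2\Delta^{-2d}e^{-2(|\nu|/\Delta)^\beta}.
\]
Almost surely, the Fourier coefficients of $g$ decay as required.

Lemma \ref{ingham} gives (A1). For $n\ge m^2$ we have $(\Delta(n)/\Delta)^\beta\le C'(n/m^2)^\alpha$. So the same lemma gives (A2), with $b$ independent of $m$. Since $\kappa m=c_Lm^{1-2t}$, (A3) holds for large $m$.

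Next we estimate the size of $g-g_0$. For each $s''\ge0$ we have $\sum c_\nu^2|\nu|^{2s''}=O(\sigma^2\Delta^{2s''})$. This bounds the pointwise variance of the derivative of order $s''$ of the Gaussian function $g-g_0$. Hence, for every finite $u$, the $u$-th moment of its Sobolev norm in $W^{s'',u}$ is $O((\sigma\Delta^{s''})^u)$. Take $u$ large and apply the Sobolev embedding with $s''=s'$, noting that $\sigma\Delta^{s'}\le C'm^{-c'}$. Apply it also with $s''=2$, to control $\Lip g$. We find that the event
\[
\Gc'=\Gc\cap\{\|g-g_0\|_{C^s}<\delta\}
\]
has probability $1-O(m^{-10})$.

It remains to show that $v(\phi)>0$ on a subset of $\Gc'$ of positive probability. Let $V=\iint(\sum_{n<N}\phi\circ F^n_\theta)^2dz\,d\theta$. Then $V\le N^2$, and $\E V\ge c\sigma^2N$ by (A1) and Lemma \ref{var}. Almost surely on $\Gc$,
\[
Nv(\phi)-V=2\sum_{n\ge1}\min\{n,N\}\,R_n.
\]
We have $\E[\one_\Gc|R_n|]\le e^{-\kappa n/512}$ for all $n\ge8$. For $n\le N$ this follows from admissibility and (A1), and for $n\ge N$ from Proposition \ref{main}(a). Therefore
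\[
N\,\E[\one_{\Gc'}v(\phi)]\ge c\sigma^2N-C\kappa^{-2}-N^2(1-\P(\Gc'))\ge c'm^{2-2t}-C'm^{4t}.
\]
This is positive for large $m$, because $t<1/3$. Propositions \ref{AC} and \ref{Bab} complete the proof. \qed

\appendix
\section{Two classical estimates}

\begin{lem}\label{bessel}
Let $z\ge0$. Then $|J_h(z)|\le e^{-|h|/3}$ for all integers $h$ with $|h|\ge2z$. For $1<u<2$,
\[
\sum_{h\in\Z}|J_h(z)|^{2u}\le C_u(1+z)^{1-u}.
\]
\end{lem}

\begin{proof}
We have $2\pi J_h(z)=\int_0^{2\pi}e^{i\varphi(t)}dt$ with $\varphi(t)=z\sin t-ht$. Shifting the contour by $\pm i$ gives $|J_h(z)|\le e^{z\sinh1-|h|}$, which implies the first bound.

For the second we use van der Corput's lemma \cite[Chapter VIII]{St}: the integral of $e^{i\varphi}$ over an interval on which $|\varphi^{(j)}|\ge R$ is $O(R^{-1/j})$, provided $\varphi'$ is monotone when $j=1$. Suppose that $w:=z+|h|\ge1$, and put $Y=|z^2-h^2|$. Direct computation gives
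\[
|\varphi'|+|\varphi''|+|\varphi'''|\ge w/2,\qquad(\varphi'')^2+w|\varphi'|\ge Y.
\]
Splitting the circle into boundedly many arcs, we obtain
\[
|J_h(z)|\le Cw^{-1/3}\qquad\text{and}\qquad|J_h(z)|\le C(Y^{-1/4}+w/Y).
\]
Use the first bound if $Y\le w^{4/3}$, and the second otherwise. This gives
\[
J_h(z)^2\le C(1+z+|h|)^{-1/2}\big(1+\big|z-|h|\big|\big)^{-1/2},
\]
which holds trivially when $w<1$. Now sum the $u$-th powers.
\end{proof}

The second estimate is an inequality of Ingham type.

\begin{lem}\label{ingham}
Assume (H1), and let $\Delta(n)=\lceil n^\tau/\gamma\rceil\,\lceil\log_22n\rceil$. There is a probability vector $\varpi^{(n)}$ supported on $\{\nu\in\Z^d:0<|\nu|\le\Delta(n)\}$ with the following property. If the coefficients in \eqref{gen} satisfy $c_\nu^2\ge2\sigma^2\varpi^{(n)}_\nu$ for all $\nu$, then $\Sigma_n\ge\sigma^2\Id$. In particular,
\[
\Sigma_n\ge\tfrac12\min\{c_\nu^2:0<|\nu|\le\Delta(n)\}\,\Id.
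\]
\end{lem}

\begin{proof}
Let $R=\lceil n^\tau/\gamma\rceil$, and define $\varpi^{(n)}$ by
\[
H(\theta)=\prod_{i=1}^d\Big(\frac1R\sum_{h=1}^Re(h\theta_i)\Big)^{\lceil\log_22n\rceil}=\sum_\nu\varpi^{(n)}_\nu e(\nu\cdot\theta).
\]
For $0<|j|<n$, some coordinate of $j\omega$ is at distance at least $1/R$ from $\Z$. The corresponding average has modulus at most $1/2$, so $|H(j\omega)|\le1/(2n)$. Also $H(0)=1$. For $u\in\R^n$ we conclude that
\[
\langle\Sigma_nu,u\rangle=\sum_\nu c_\nu^2\Big|\sum_ju_je(j\nu\cdot\omega)\Big|^2\ge2\sigma^2\sum_{i,j}u_iu_jH\big((i-j)\omega\big)\ge\sigma^2\sum_ju_j^2.\qedhere
\]
\end{proof}

\end{document}
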